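\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\DHJ}{\operatorname{DHJ}}
\newcommand{\HJ}{\operatorname{HJ}}
\newcommand{\bx}{\operatorname{Box}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Val}{\operatorname{Val}}

\title{Reasonable bounds for the density Hales--Jewett theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

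\begin{abstract}
Let $A\subseteq[k]^n$ have density $\delta$. We prove that $A$ contains a combinatorial line once $n$ exceeds a tower of exponentials of height $2^{O(k^2)}$ with $1/\delta$ on top. Thus, over every fixed alphabet, the density of a line-free set is at most the reciprocal of a finitely iterated logarithm of $n$. It follows that the Hales--Jewett numbers are bounded by a tower function, which improves Shelah's bound of 1988 by one level of the Grzegorczyk hierarchy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of Ramsey theory can be deduced from the Hales--Jewett theorem \cite{HJ} and its density version. Let $\ell$ be a word of length $n$ over $[k]\cup\{*\}$ which contains at least one $*$, and let $\ell(i)$ be the result of replacing every $*$ by $i$. The set $\{\ell(1),\dots,\ell(k)\}$ is called a \emph{combinatorial line}. Furstenberg and Katznelson \cite{FK91} proved that every subset of $[k]^n$ of density at least $\delta$ contains such a line, provided that $n$ is at least some threshold. We write $\DHJ(k,\delta)$ for the least threshold.

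Their proof uses ergodic theory and gives no bound, as does a later proof of Austin \cite{Aus}. The first bounds came from the Polymath project \cite{Pol}, whose argument was simplified by Dodos, Kanellopoulos and Tyros \cite{DKT}. These bounds are of tower type for $k=3$ and climb one level of the Ackermann hierarchy with each further letter. A recent preprint of Shelah \cite{She26} gives a primitive recursive bound. It lies in the Grzegorczyk class $\mathcal E^5$, which allows iteration of the tower function.

A bound is customarily called \emph{reasonable} if it is a tower whose height does not depend on $\delta$. Sperner's theorem gives $\DHJ(2,\delta)=O(\delta^{-2})$. Bhangale, Khot, Liu and Minzer \cite{BKLM3} obtained a reasonable bound for $k=3$, by showing that line-free subsets of $[3]^n$ have density $O((\log\log\log\log n)^{-c})$. To our knowledge the problem was open for every $k\ge4$. We settle it for all $k$. Let $\exp_h$ denote the $h$-fold iterate of $x\mapsto2^x$.

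\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $k\ge2$ and $\delta\in(0,1]$,
\[\DHJ(k,\delta)\le\exp_{2^{Ck^2}}(1/\delta).\]
\end{theorem}

The one substantial result that we use without proof is an inverse theorem for $3$-wise correlations from \cite{BKLM6}, stated below as Theorem~\ref{thm:bklm}. We have made no effort to reduce the height of the tower.

\subsection{Colorings and multidimensional patterns}
Let $\HJ(k,q)$ be the least $n$ such that every $q$-coloring of $[k]^n$ has a monochromatic line. Shelah \cite{She88} bounded this function within $\mathcal E^5$, using one application of the tower function for each letter, and later asked for its order of magnitude \cite[Question~8.1]{She99}. Conlon \cite{Con} proved a doubly exponential bound for $k=3$. Applying Theorem~\ref{thm:main} to the largest color class gives a single tower, and hence a bound in $\mathcal E^4$.

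\begin{corollary}
For all $k,q\ge2$ we have $\HJ(k,q)\le\exp_{2^{Ck^2}}(q)$.
\end{corollary}

Theorem~\ref{thm:main} also makes the multidimensional Szemer\'edi theorem \cite{FK78} quantitative. For that theorem, reasonable bounds were first obtained by Gowers \cite{Gow01} in one dimension and by Shkredov \cite{Shk} for corners. Hypergraph regularity \cite{Gow07,NRS,RS} handles all patterns, with Ackermann-type bounds.

\begin{corollary}
Let $P=\{p_1,\dots,p_k\}\subseteq\mathbb Z^d$. If $N\ge C_P\,\delta^{-1}\exp_{2^{Ck^2}}(2/\delta)$, then every $A\subseteq[N]^d$ of density $\delta$ contains a set $y+tP$ with $t$ a positive integer.
\end{corollary}
\begin{proof}
Let $n=\DHJ(k,\delta/2)$. For uniform $y\in[N]^d$, the set $\{x\in[k]^n:y+\sum_cp_{x_c}\in A\}$ has expected density $\delta-O_P(n/N)\ge\delta/2$. So for some $y$ it contains a line, which yields the pattern.
\end{proof}

\subsection{Organization of the paper}
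Section~\ref{sec:over} sketches the argument and fixes conventions. Section~\ref{sec:tools} collects the analytic tools. Sections~\ref{sec:amal}--\ref{sec:repl} prove the replacement theorem, which is the main new ingredient. Section~\ref{sec:final} deduces Theorem~\ref{thm:main} from it.

\section{Overview of the Proof}\label{sec:over}

\subsection{Points versus lines}
Say that a function on words has \emph{type $S$} if it depends only on the positions of the letters in $S$. The event $\ell(i)\in A$ has type $[k]\setminus\{i\}$. As in the removal-lemma proofs \cite{Aus,Gow07,NRS,RS}, we consider a coloring $\xi_S$ of type $S$ for each $S\subsetneq[k]$. We compare the joint law of the colors at a random point with their joint law at a random line, and eliminate the colorings one at a time, largest $S$ first.

On a line, weak regularity in the style of Frieze and Kannan \cite{FrK} lets us replace $\xi_S$ by a function of colorings of smaller types. The difficulty is to do the same at a point. We show that if $\xi_S$ satisfies certain constraints with probability $\delta$, then some function of smaller types satisfies them with probability $\kappa(\delta)$, \emph{independently of the number of colors}. The function $\kappa$ involves the theorem for $k-1$ letters only $O(k^2)$ times.

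This works whenever $|S|\ge2$. When $|S|=1$ the obstructions are linear phases, and we make them constant on subspaces of dimension $n^{\Omega(1)}$, in the manner of \cite{Shk,BKLM3}. A polynomial loss in dimension can be repeated many times without making the tower taller.

\subsection{An auxiliary cube}
Let $J=[k]\setminus S$. To find the replacement, we build an artificial array of color tuples indexed by $(J\cup\{*\})^N$. Every entry has approximately the law of the colors at a point, and along a line of the array the color $\xi_S$ is resampled. Since $|J|+1<k$, the induction hypothesis applies to this array.

We build it by gluing conditionally independent copies over nested blocks of coordinates, whose sizes grow as in Shelah's argument \cite{She88}. One gluing for each of the $N$ coordinates would cost a tower of height $N$. Suppose, however, that $\xi_S$ is determined by colorings of smaller types and by phases that are linear in one letter. Resampling is then a translation of a torus. Translations can be added, and so one gluing for each \emph{letter} of $J$ suffices.

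\subsection{Lifts}
To reach this linear situation, we split every letter of $S$ into $|J|$ letters. Over the larger alphabet a replacement exists by Cauchy--Schwarz. We then merge the new letters two at a time. Each merge introduces only linear phases, which we eliminate as above. The splitting is a finite analogue of Host's magic extensions \cite{Hos}. The descent resembles the abelian layers of Host and Kra \cite{HK} and the degree lowering of Peluse \cite{Pel}.

\subsection{Notation}
Put $\T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. We write $\be_a$ for the probability vector concentrated at $a$, and $\mathcal C$ for complex conjugation. Norms of vector-valued functions average over the domain and sum over the entries. The distance between probability laws is total variation. We omit integer parts.

For a word $x$ let $Y_\sigma(x)=\{c:x_c=\sigma\}$ and $Y_T=(Y_\sigma)_{\sigma\in T}$. Thus a function has type $T$ if it depends only on $Y_T$. It is \emph{$\sigma j$-insensitive} if it is unchanged when any occurrence of $\sigma$ is replaced by $j$, or conversely. An $m$-dimensional \emph{subspace} is given by $m$ disjoint nonempty wildcard sets, with fixed letters elsewhere. We identify it with a cube of dimension $m$. Passing to a subspace preserves types.

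\textbf{Parameters.} Fix $k\ge3$ and $H\ge1$ such that $\DHJ(k',\delta)\le\exp_H(1/\delta)$ for all $2\le k'<k$ and all $\delta$. A quantity is \emph{bounded} if it is at most $\exp_{k^{O(1)}H}(X)$. Here the $O(1)$ is absolute, and $X$ is the sum of the parameters of the statement at hand, with small parameters such as $\delta,\eta,\gamma$ counted by their reciprocals. A positive quantity is \emph{non-negligible} if its reciprocal is bounded. The term \emph{$1$-bounded} keeps its usual meaning $|f|\le1$.

The dimension $n$ is never a parameter, and it is assumed to exceed a suitable bounded quantity. A dimension is \emph{large} if it is at least $n^{1/F}$, and $o(1)$ denotes a quantity of size at most $n^{-1/F}$, for some bounded $F$.

\section{Lifts, Box Norms, and Inverse Theorems}\label{sec:tools}

Fix a nonempty set $S\subsetneq[k]$, and relabel so that $J=[k]\setminus S=[r]$.

\begin{definition}
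A \emph{lift} is an alphabet $\Sigma=T\sqcup J$, where $T$ is a partition of $S\times J$ each of whose classes lies in some $\{s\}\times J$. Its measure $\mu$ gives mass $1/k$ to $j\in J$ and mass $|\sigma|/(kr)$ to $\sigma\in T$.
\end{definition}

The coarsest lift is $[k]$ with the uniform measure, and the finest has $T=S\times J$. We regard a function on a coarser lift as a function on each finer one. When dealing with functions of type $T$, we merge $J$ into a single letter $\bullet$. Note that $|\Sigma|\le k^2$ and that all atoms of $\mu$ are at least $k^{-2}$. By Pinsker's inequality,
\begin{equation}\label{eq:tv}
\max_\sigma|\mu'(\sigma)-\mu(\sigma)|\le\eps\quad\Longrightarrow\quad d_{\rm TV}(\mu'^{\otimes n},\mu^{\otimes n})\le k^2\eps\sqrt n.
\end{equation}

A \emph{random restriction to dimension $d$} leaves a uniformly random set of $d$ coordinates free, and fixes the others independently according to $\mu$. For $f$ of type $T$, let
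\[\|f\|_\square=\sup\Big|\E f\prod_{\sigma\in T}g_\sigma\Big|,\]
where $g_\sigma$ is $1$-bounded and has type $T\setminus\{\sigma\}$. Let $\|f\|_{\square,d}$ be the average of this norm over random restrictions to dimension $d$. It can only grow as $d$ decreases. The same \emph{monotonicity} holds for the maximum of an expectation over any class that is closed under restrictions.

\subsection{Box norms and windows}

\begin{lemma}\label{lem:product}
Let $(x_c,y_c)$, $c\in[n]$, be i.i.d., with $x_c\in T\cup\{\bullet\}$. Suppose that each atom of the law of $x_c$ is within $n^{-2/3}$ of that of $\mu$. Suppose also that, for some $y^\circ$, we have $\Pr[x_c=\sigma,y_c=y^\circ]\ge n^{-3/4}$ for all $\sigma\in T\cup\{\bullet\}$. Let $f$ and the $g_\sigma$ be $1$-bounded, with $g_\sigma(\cdot,y)$ of type $T\setminus\{\sigma\}$ for each $y$. Then
\[\Big|\E f(x)\prod_{\sigma\in T}g_\sigma(x,y)\Big|\le\|f\|_{\square,n^{1/5}}+o(1).\]
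\end{lemma}
\begin{proof}
We can mark the coordinates independently with probability $n^{-3/4}$, in such a way that a marked coordinate has $y_c=y^\circ$ and $x_c\sim\mu$. Condition on the marked set and on the unmarked pairs. The conditional expectation is at most the $\square$-norm of the corresponding restriction of $f$. By \eqref{eq:tv}, we may take the unmarked $x_c$ to have law $\mu$ at a cost of $o(1)$. With probability $1-o(1)$ at least $n^{1/5}$ coordinates are marked, so monotonicity finishes the proof.
\end{proof}

Define a random pair of words $(x,x')$, independently in each coordinate, as follows. Sample $x_c\sim\mu$ and a uniform $\sigma\in T$. If $x_c\in\{\sigma,j_\sigma\}$, sample $x'_c$ afresh from $\mu$ conditioned on $\{\sigma,j_\sigma\}$. Otherwise put $x'_c=x_c$. Here the letters $j_\sigma\in J$ are arbitrary, and once $J$ is merged the law does not depend on them. Each of the pairs $(\sigma,\bullet)$, $(\bullet,\sigma)$ and $(\bullet,\bullet)$ has probability at least $k^{-5}$.

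For $\omega\in\{0,1\}^T$, let $x^\omega$ be the word over $T\cup\{\bullet\}$ which takes $Y_\sigma$ from $x$ if $\omega_\sigma=0$ and from $x'$ if $\omega_\sigma=1$. These sets are disjoint. For $f$ of type $T$ put
\[\bx(f)=\E\prod_{\omega}\mathcal C^{|\omega|}f(x^\omega).\]

We also need small random subspaces. To \emph{open a window} $X=\Sigma^d$ in $\Sigma^n$, treat each coordinate independently. It joins each of $d$ wildcard sets with probability $n^{-3/4}$, stays free with probability $1/2$, and is otherwise fixed to a letter sampled from $\mu$. We write $(x,u)$ for the word with free part $x$ and with $u\in X$ on the wildcard sets. For bounded $d$, \eqref{eq:tv} gives the following.
\begin{equation}\label{eq:window}
\parbox{0.85\textwidth}{For each fixed $u\in X$, the cube $\{(x,u)\}_x$ is within $o(1)$ in law of a random restriction to a random dimension which is at least $n/3$.}
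\end{equation}

\begin{lemma}\label{lem:box}
Let $f$ be $1$-bounded and of type $T$ on $\Sigma^n$.
\begin{enumerate}
\item If each $g_\sigma$ is $1$-bounded and $\sigma j_\sigma$-insensitive for some $j_\sigma\in J$, then $|\E f\prod_{\sigma\in T} g_\sigma|^{2^{|T|}}\le\bx(f)$. This holds for every $n$.
\item $\bx(f)\le\|f\|_{\square,n^{1/5}}+o(1)$.
\item If we open a window $\Sigma^d$, then on average over the window and $x$,
\[\E\bx(f(x,\cdot))\le\|f\|_{\square,n^{1/5}}+k^2e^{-d/k^5}+o(1).\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $B_\sigma$ be the set of coordinates that were resampled using $\sigma$. Condition on these sets and on the letters outside them. We are left with the product space $\prod_\sigma\{\sigma,j_\sigma\}^{B_\sigma}$, on which $g_\sigma$ does not depend on the factor indexed by $\sigma$. Apply Cauchy--Schwarz once in each factor, and then Jensen's inequality.

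For (2), note that $f(x^\omega)$ has type $T\setminus\{\sigma\}$ as a function of $x$ whenever $\omega_\sigma=1$. So Lemma~\ref{lem:product} applies with $y=x'$ and $y^\circ=\bullet$.

For (3), condition on the pair $(u,u')$ in the definition of $\bx$ on the window. Except with probability $k^2e^{-d/k^5}$, every $(\sigma,\bullet)$ with $\sigma\in T$ occurs among its coordinates. The coordinates of the pair of words $(x,u),(x,u')$ are then i.i.d.\ and satisfy the hypotheses of Lemma~\ref{lem:product}. We conclude as in (2).
\end{proof}

\subsection{Linear phases}
A law on triples is \emph{pairwise connected} if the support of each of its three two-variable marginals is a connected bipartite graph.

\begin{theorem}[{\cite[Theorem~2]{BKLM6}}]\label{thm:bklm}
Let $\pi$ be a pairwise connected law on a product of three finite sets. For $0<\eta\le1/2$ there is $\beta\ge\exp(-\eta^{-O_\pi(1)})$ with the following property. Suppose that $f_1,f_2,f_3$ are $1$-bounded and $|\E_{\pi^{\otimes n}}f_1(x)f_2(y)f_3(z)|\ge\eta$. Write the first marginal of $\pi$ as $\beta U+(1-\beta)\pi'$, with $U$ uniform. Leave each coordinate free with probability $\beta$, and otherwise fix it according to $\pi'$. Then, with probability at least $\beta$, the restriction of $f_1$ has correlation at least $\beta$ under $U$ with a product $\prod_cP_c(x_c)$ of $1$-bounded functions.
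\end{theorem}

We use this theorem for just one law $\pi$, so its constant is absolute.

\begin{lemma}\label{lem:phase}
Let $\pi$ be a law on triples with first entry in $\{0,1\}$. Suppose that it gives mass at least $k^{-5}$ to each of $(1,y,z)$, $(0,y',z)$ and $(0,y,z')$, where $y\ne y'$ and $z\ne z'$. Let $f_1,f_2,f_3$ be $1$-bounded with $|\E_{\pi^{\otimes n}}f_1f_2f_3|\ge\eta$, where $n$ is arbitrary.

There is a non-negligible $\rho=\rho(\eta)$ with the following property. Mark each coordinate with probability at most $\rho$, so that the pairs consisting of $x_c$ and its mark are i.i.d. Condition on the marks and on the unmarked $x_c$. Then the maximum over $\theta\in\T^n$ of $|\E f_1(x)e(\sum_c\theta_cx_c)|$ is on average at least $\rho$.
\end{lemma}
\begin{proof}
The uniform law $\pi_0$ on the three triples is pairwise connected. Write $\pi$ as a mixture in which $\pi_0$ has weight $3k^{-5}$, and fix all coordinates drawn from the other component. With probability at least $\eta/2$, the correlation is still at least $\eta/2$. Apply Theorem~\ref{thm:bklm} to $\pi_0$. By convexity we may take every $P_c$ to have modulus one.

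This gives an average maximum of at least $\eta\beta^2/2$, for a marking in which the events ``marked and $x_c=0$'' and ``marked and $x_c=1$'' each have probability $3k^{-5}\beta/2$. Any marking of smaller probability is obtained from this one by discarding marks. Further conditioning can only increase the average maximum.
\end{proof}

Given $\tau\in T$, write $T'=T\setminus\{\tau\}$. A map $\theta:\Sigma^n\to\T^D$ is \emph{$\tau$-linear} if
\[\theta(x)=\theta_0(x)+\sum_{c\in Y_\tau(x)}\theta_c(x),\]
where $\theta_0,\dots,\theta_n$ are arbitrary functions of type $T'$. This class is closed under restrictions and integer linear combinations.

\begin{lemma}\label{lem:merge}
Let $\Sigma^+$ be a lift obtained from $\Sigma$ by splitting $\tau$ into $\tau_0$ and $\tau_1$. Let $f$ be $1$-bounded and of type $T$ on $\Sigma^n$, and suppose that its $\square$-norm, computed over $\Sigma^+$, is at least $\eta$. Then, on a random restriction of $\Sigma^n$ to dimension $n^{1/5}$, the maximum of $\|f\,e(\theta)\|_\square$ over $\tau$-linear $\theta$ has non-negligible expectation.
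\end{lemma}
\begin{proof}
By Lemma~\ref{lem:box}(1), over $\Sigma^+$ we have $\bx(f)\ge\eta_1:=\eta^{2^{|T|+1}}$. In this average condition on $Y=Y_{T'}(x)$ and $Y'=Y_{T'}(x')$. Let $I$ be the set of coordinates that occur in neither. For $y\in\{0,1\}^I$ put
\[F(y)=\prod_{\omega\in\{0,1\}^{T'}}\mathcal C^{|\omega|}f(Y^\omega,y),\]
where $y$ specifies the positions of $\tau$. Then
\[\bx(f)=\E F(y^{00})\overline{F(y^{01})}\,\overline{F(y^{10})}F(y^{11}),\]
where the two superscripts record whether $Y_{\tau_0}$ and $Y_{\tau_1}$ come from $x$ or from $x'$.

The triples $(y_c^{00},y_c^{01},y_c^{10}y_c^{11})$, whose last entry is a string of two bits, are i.i.d.\ for $c\in I$. The values $(\tau_0,\bullet)$, $(\bullet,\bullet)$ and $(\bullet,\tau_1)$ of $(x_c,x'_c)$ produce the triples $(1,1,00)$, $(0,0,00)$ and $(0,1,01)$. Hence, with probability at least $\eta_1/2$ over $Y$ and $Y'$, Lemma~\ref{lem:phase} applies to $F$ with $\rho=\rho(\eta_1/2)$.

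Now view $x$ as a word over $T\cup\{\bullet\}$. Mark each coordinate with probability $k^{-5}\rho$, using only $x_c$, the event $x'_c\in T'$ and fresh randomness. We can do this so that a marked coordinate has $x'_c\notin T'$ and $x_c\sim\mu$. A coordinate of $I$ is then marked with probability at most $\rho$. Condition on the marks, on $Y'$ and on the unmarked part of $x$.

For each value of $Y$, choose the best coefficients $\theta_c$ in Lemma~\ref{lem:phase}, and choose $\theta_0$ to make the correlation nonnegative. This defines a $\tau$-linear $\theta$ on the marked coordinates for which $\E F(y^{00})e(\theta)$ is on average at least $\eta_1\rho/2$. But $F(y^{00})$ is $f(x)$ times $1$-bounded functions of types $T\setminus\{\sigma\}$, $\sigma\in T'$. The marks are independent of $x$, so the lemma follows by monotonicity.
\end{proof}

\section{Constraint Systems and Amalgamation}\label{sec:amal}

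Let $Q\ge2$. A Boolean function on $[k]^n$ is \emph{$Q$-simple} if it is a function of colorings $\zeta_s:[k]^n\to[Q]$, $s\in S$, where $\zeta_s$ has type $S\setminus\{s\}$. A Boolean function on $\Sigma^n$ is \emph{basic} if it is $Q$-simple or has type $T\setminus\{\sigma\}$ for some $\sigma\in T$. Any function of at most $M$ basic functions is called \emph{$M$-low}. These classes consist of functions of type $T$, and are closed under passing to subspaces.

It is essential that \emph{$Q$ is not a parameter} in Sections~\ref{sec:amal}--\ref{sec:repl}: no bound there depends on it. In these sections we assume that $|S|\ge2$, so that $r+1<k$.

\begin{definition}
A \emph{constraint system of size $M$} on $[k]^n$ consists of:
\begin{itemize}
\item a tuple $\phi$ of at most $M$ functions, each $Q$-simple;
\item $is$-insensitive colorings $b_{is}:[k]^n\to[M]$ for $i\in J$ and $s\in S$;
\item predicates $\mathsf P_*(\phi,b)$ and $\mathsf P_i(\alpha,\phi,b_i)$ for $i\in J$, where $\alpha\in[M]$, $b_i=(b_{is})_{s\in S}$ and $b=(b_i)_{i\in J}$.
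\end{itemize}
Let $G_\alpha(x)\in\{0,1\}$ indicate that all the predicates hold for $\alpha$, $\phi(x)$ and $b(x)$. The \emph{value} of $a:\Sigma^n\to[M]$ is $\val(a)=\E G_{a(x)}(x)$. If $p$ takes values in the probability vectors on $[M]$, we put $\val(p)=\E\langle p,G\rangle$.
\end{definition}

If $p$ is measurable with respect to a partition, then by linearity some $[M]$-valued function measurable with respect to that partition has value at least $\val(p)$. Let $\Val_\Sigma(M',d)$ be the expected maximum value of an $M'$-low function on a random restriction to dimension $d$. For $\delta>0$ put
\begin{equation}\label{eq:eps}
N=\DHJ(r+1,\delta/4),\qquad\eps=\eps(\delta)=\frac{\delta}{8(r+2)^N}.
\end{equation}

The next lemma is our only use of the theorem for smaller alphabets. Let $X_1,\dots,X_r$ be cubes over $\Sigma$, and let $U_i=X_{i+1}\times\dots\times X_r$, so that $U_r$ is a point. Consider a random constraint system of size $M$ on $U_0$, with fixed predicates. Consider also random functions $a_v:U_0\to[M]$ for $v\in\{0,\dots,r+1\}^N$.

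For $w\in\{0,1\}^N$ and $x_{\le i}\in X_1\times\dots\times X_i$, define the \emph{pattern}
\[\pi_i^w(x_{\le i})=\Big(\phi(x_{\le i},\cdot),\ \big(a_{v+w}(x_{\le i},\cdot)\big)_{v\in\{0,\dots,i\}^N}\Big),\]
which is a tuple of functions on $U_i$. Let $K_i$ be the number of possibilities for a pattern together with $2^{rN}$ copies of $b$ on $U_i$. This number is bounded in terms of $M$, $\delta$ and $|U_i|$. For $f$ on $X_i$ put $\|f\|_{(i)}=\sup|\E f\prod_{\sigma\in T}g_\sigma|$, where $g_\sigma$ is $1$-bounded and $\sigma i$-insensitive.

\begin{lemma}[Amalgamation]\label{lem:amal}
Suppose that $\E\val(a_0)\ge3\delta/4$. Suppose also that, for every $i\in J$, every $w$ and every pattern $\pi$,
\begin{equation}\label{eq:amal}
\E\big\|\one[\pi_i^w=\pi]-\one[\pi_i^0=\pi]\big\|_{(i)}\le\frac{\eps}{rK_i},
\end{equation}
where the norm is taken in $x_i$ and the expectation includes $x_{<i}$. Then $\E\val(a_\beta)\ge\eps$ for some nonzero $\beta\in\{0,1\}^N$.
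\end{lemma}
\begin{proof}
Sample $x_1,\dots,x_r$ in turn, restricting all functions as we go. After step $i$ we will have random colorings $b^{\mathbf w}$ on $U_i$, with the same insensitivities as $b$, indexed by $\mathbf w=(w_1,\dots,w_i)\in(\{0,1\}^N)^i$. Write $|\mathbf w|=w_1+\dots+w_i$. We maintain two properties.
\begin{enumerate}
\item For each $\mathbf w$, the law of $(\phi,(a_{v+|\mathbf w|})_{v\in\{0,1\}^N},b^{\mathbf w})$ on $U_i$ is within $i\eps/r$ of the law of $(\phi,(a_v)_{v\in\{0,1\}^N},b)$ on $U_i$.
\item For $j\le i$, the component $b_j^{\mathbf w}$ does not depend on $w_j$.
\end{enumerate}
For $i=0$ take $b$ itself.

At step $i$, sample $x_i$. Let $\mathbf b$ be the family from step $i-1$, restricted to $U_i$, and let $\mathbf b_i$ be the family of its $i$th components. As a function of $x_i$, the indicator that $\mathbf b_i$ takes a given value is a product of $si$-insensitive functions over $s\in S$. It is therefore an allowed test for $\|\cdot\|_{(i)}$. By \eqref{eq:amal}, the laws of $(\pi_i^w,\mathbf b_i)$ and $(\pi_i^0,\mathbf b_i)$ are within $\eps/r$.

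Consider the conditional law of $\mathbf b$ given $(\pi_i^0,\mathbf b_i)$. For each $w$, evaluate this kernel at $(\pi_i^w,\mathbf b_i)$ and sample the family $(b^{\mathbf w,w})_{\mathbf w}$ from it. If the kernel is undefined there, use $\mathbf b$ instead. Then $(\pi_i^w,(b^{\mathbf w,w})_{\mathbf w})$ is within $\eps/r$ in law of $(\pi_i^0,\mathbf b)$. This gives (1), because $v+|\mathbf w|\in\{0,\dots,i\}^N$ for the old indices $\mathbf w$. Property (2) holds for $j=i$ by construction. It holds for $j<i$ because each new family is a possible value of $\mathbf b$.

After step $r$, every function has become a single value. Identify a word in $(J\cup\{*\})^N$ with the $\mathbf w$ in which $w_i$ indicates the positions of $i$. Call it \emph{good} if $(a_{|\mathbf w|},\phi,b^{\mathbf w})$ satisfies all the predicates. By (1), the expected density of good words is at least $\delta/2$. So with probability at least $\delta/4$ they have density at least $\delta/4$, and then they contain a line over the alphabet $J\cup\{*\}$. There are at most $(r+2)^N$ lines, so some fixed line is good with probability at least $2\eps$.

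Let $\beta$ indicate the wildcard set of this line, and let $\mathbf w$ be its point with $*$ on that set. Its point with $i$ on that set is obtained by adding $\beta$ to $w_i$. When the line is good, $\mathsf P_*(\phi,b^{\mathbf w})$ holds, and by (2) so does $\mathsf P_i(a_{|\mathbf w|+\beta},\phi,b_i^{\mathbf w})$ for each $i$. Now (1) with $v=\beta$ gives $\E\val(a_\beta)\ge2\eps-\eps$.
\end{proof}

\section{Eliminating Linear Phases}\label{sec:phases}

Fix $\tau\in T$. Let $\|f\|_{[L]}$ be the largest correlation of $f$ with a $1$-bounded $L$-low function, and let $\|f\|_{[L],d}$ be its average over random restrictions to dimension $d$. A $1$-bounded function is a combination of indicators of the same type, with total weight at most $4$. Hence
\begin{equation}\label{eq:four}
\|fh\|_\square\le4^{|T|}\|f\|_{[L+|T|]}\quad\text{whenever $h$ is $1$-bounded and $L$-low.}
\end{equation}

We first split the domain of a linear phase into a part where it is nearly low and a part where it is uniform.

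\begin{lemma}\label{lem:dich}
Let $g_j=e(\theta_j)$ for $j\in[P]$, where each $\theta_j:\Sigma^n\to\T$ is $\tau$-linear. Let $L\ge1$ and $\eta,\gamma>0$. There are a bounded $M'$ and a large dimension $m$ with the following property. On a random restriction to dimension $m$ we can choose sets $E_j$ of type $T'$, and $M'$-low functions $h_j$ of modulus one, such that
\[\E\|(g_j-h_j)\one_{E_j}\|_1\le\gamma\quad\text{and}\quad\E\|g_j\one_{E_j^c}\|_{[L],m^{1/5}}\le\eta\qquad\text{for all }j.\]
\end{lemma}
\begin{proof}
Start with $m=n$ and with every $E_j$ empty. Suppose that the second inequality fails for $g=g_j$ and $E=E_j$. Restrict to dimension $m^{1/5}$, choose the best test function $h$, and put $f=gh\one_{E^c}$. Then $|\E f|>\eta$ on average.

Choose $d=m^{1/10}$ random disjoint blocks of $d$ coordinates each. Let $f_l$ be the conditional expectation of $f$ given $Y_{T'}$ and the letters outside the first $l$ blocks. The differences $f_{l-1}-f_l$ are orthogonal. So for uniform $l\in[d]$ we have
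\[\E|f_{l-1}-f_l|\le d^{-1/2},\qquad\E|f_l|>\eta.\]
Restrict at random to the $l$th block. There $f_l$ has type $T'$ and vanishes on $E$. Thus $E'=\{|f_l|\ge\eta/2\}$ has type $T'$, is disjoint from $E$, and has expected measure at least $\eta/2$.

Let $x'$ be obtained from $x$ by resampling, within $\{\tau,\bullet\}$, all letters $\tau$ and $\bullet$ in the first $l-1$ blocks. Outside $E$ we have
\[f_{l-1}(x)=g(x)\,\E_{x'}\big[h(x')\,g(x')\overline{g(x)}\big].\]
The law of the resampled letters does not depend on the free coordinates. For each outcome, $h(x')$ is an $L$-low function of the free coordinates. By linearity, $g(x')\overline{g(x)}$ has type $T'$.

Fix a non-negligible $\gamma'$. Sample boundedly many outcomes, and round the functions of type $T'$ to boundedly many values. This gives a function $\psi$ of boundedly many basic functions with $\E|f_l-g\psi|\one_{E^c}\le\gamma'$. On $E'$ we have
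\[\big|g-\operatorname{sgn}(f_l)\overline{\operatorname{sgn}(\psi)}\big|\le\frac4\eta\,|f_l-g\psi|,\]
where $\operatorname{sgn}z=z/|z|$ and $\operatorname{sgn}0=1$. Round $\operatorname{sgn}(f_l)$ to within $\gamma'$, use the resulting product as $h_j$ on $E'$, and add $E'$ to $E_j$.

This step can occur at most $2P/\eta$ times. Each occurrence adds boundedly many basic functions and an error of $O(\gamma'/\eta)$, and takes the tenth root of the dimension. It remains to choose $\gamma'$ small enough.
\end{proof}

\begin{proposition}\label{prop:elim}
Consider a constraint system of size $M$. Let $\theta:\Sigma^n\to\T^D$ be $\tau$-linear, and let $\psi$ be a tuple of at most $M$ basic functions which includes $\phi$. Let $\Psi(\cdot,\cdot)\in[M]$ be constant in its first argument on the cells of the grid of mesh $1/M$ in $\T^D$. Let $t$ be uniform in $[0,1/M)^D$. If
\[\E_t\val\big(\Psi(\theta+t,\psi)\big)\ge\delta,\]
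then $\Val_\Sigma(M',d)\ge\eps(\delta)/2$ for some bounded $M'$ and some large $d$.
\end{proposition}
\begin{proof}
\textbf{Parameters.} We choose $X_i=\Sigma^{d_i}$ for $i=r,\dots,1$ in turn. Suppose that $U_i$ is known, and put $\eps_i=\eps/(10rK_i)$. Take a Fej\'er kernel on $\T^D$ of bounded degree, such that the indicator of any union of grid cells is within
\[\frac{\eps_i}{(r+1)^N|U_i|M^D}\]
of its Fej\'er mean in $L^1$. Let $B_i$ bound the number of terms obtained by multiplying out $(r+1)^N|U_i|$ such means. Let $\mathcal X_i$ be the set of integer linear forms on $(\T^D)^{U_i}$ whose coefficients are at most $(r+1)^N$ times the degree in absolute value. Choose a non-negligible $\eta_i$ and a bounded $d_i$ with
\begin{equation}\label{eq:choice}
\big(4^{|T|}\eta_i+k^2e^{-d_i/k^5}\big)^{2^{-|T|}}\le\eps_i/B_i.
\end{equation}
Each of the $r$ stages costs $O(1)$ exponentials, so all these quantities are bounded. None of them depends on the parameter $\gamma$ below, which is chosen last.

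\textbf{Windows.} Carry out the following for $i=r,\dots,1$. At present we have a cube of free coordinates, with variable $y$, and windows whose product is $U_i$. Apply Lemma~\ref{lem:dich} to the phases
\[g_{i,\chi}(y)=e\big(\chi(\theta(y,\cdot))\big),\qquad\chi\in\mathcal X_i,\]
with $L=M|U_i|+|T|$, $\eta_i$ and $\gamma$. This restricts the free cube and gives sets $E_{i,\chi}$ in it. Then open the window $X_i$ in the restricted cube.

At the end we have a free variable $x$ and the windows $U_0$. The sets $E_{i,\chi}$ and the phases $g_{i,\chi}$ are now functions of $(x,x_{\le i})$. By \eqref{eq:window}, the estimates from each stage remain valid up to $o(1)$ when the later free and window variables are substituted. We discard the event, of probability $o(1)$, that some opening leaves fewer than a third of the coordinates free.

\textbf{Translations.} Let $Z$ be the torus of all functions $U_0\to\T^D$ of type $T'$. Each triple $(i,\chi,x_{\le i})$ defines a form $z\mapsto\chi(z(x_{\le i},\cdot))$ on $(\T^D)^{U_0}$. Call this form \emph{active at $x$} if $(x,x_{\le i})\in E_{i,\chi}$. The family of active forms has type $T'$ as a function of $x$. Given $x$, sample $z_1,\dots,z_N\in Z$ independently, with density proportional to
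\begin{equation}\label{eq:bohr}
\prod_{\lambda\text{ active}}|1+e(\lambda(z))|^{2P}.
\end{equation}

Suppose that there are $q$ active forms. By the pigeonhole principle, the set on which all of them lie within $\rho'$ of zero has Haar measure at least $\rho'^q$. So the probability that one of them is further than $\rho$ from zero is at most
\[\rho'^{-q}\big(\cos(\pi\rho)/\cos^q(\pi\rho')\big)^{2P}.\]
Take $\rho$ small, then $\rho'$ small, then $P$ large but bounded. Writing $z(v)=\sum_jv_jz_j$, we can ensure that
\begin{equation}\label{eq:active}
\E|e(\lambda(z(w)))-1|\le\min_i\eps_i/B_i\quad\text{for all active $\lambda$ and all $w\in\{0,1\}^N$.}
\end{equation}
With $t$ independent of everything else, define
\[a_v(u)=\Psi\big(\theta(x,u)+t+z(v)(u),\ \psi(x,u)\big),\qquad u\in U_0.\]
Then $\E\val(a_0)\ge\delta-o(1)$ by \eqref{eq:window}.

\textbf{Verifying \eqref{eq:amal}.} The indicator $\one[\pi_i^w=\pi]$ is a function of $\phi(x,x_{\le i},\cdot)$ times at most $(r+1)^N|U_i|$ indicators of the form $\one[a_{v+w}(x_{\le i},u)=\alpha]$. Replace each of the latter by its Fej\'er mean in the first argument of $\Psi$. As $t$ has density at most $M^D$, the total expected $L^1$ error is at most $\eps_i$.

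Do the same for $w=0$, multiply out and subtract. We obtain at most $B_i$ terms of the form
\[h\cdot h'\cdot g_{i,\chi}\cdot\big(e(\chi(z(w)(x_{\le i},\cdot)))-1\big).\]
Here $h$ is a fixed $1$-bounded function of $\psi(x,x_{\le i},\cdot)$, so it is $M|U_i|$-low on the cube in which $X_i$ was opened. The factor $h'$ collects the characters of $t$ and of the $z(v)$. Both $h'$ and the last factor have type $T'$ in $x_i$.

By \eqref{eq:active}, the part of such a term on $E_{i,\chi}$ has expected $L^1$ norm at most $\eps_i/B_i$. In the remaining part, absorb the factors of type $T'$ into the test function $g_\tau$ of $\|\cdot\|_{(i)}$. Lemma~\ref{lem:box}(1) and (3), together with \eqref{eq:four} and \eqref{eq:choice}, bound its expected norm by
\[2\,\E\|h\,g_{i,\chi}\one_{E_{i,\chi}^c}\|_{(i)}\le2\eps_i/B_i+o(1).\]
The total is at most $5\eps_i+o(1)$, which proves \eqref{eq:amal}. Lemma~\ref{lem:amal} now gives $\beta\ne0$ with $\E\val(a_\beta)\ge\eps$.

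\textbf{The law of $a_\beta$ is nearly low.} Fix $u\in U_0$, and let $p(x)$ be the law of $a_\beta(u)$ over $t$ and $z_1,\dots,z_N$. The density of $z_1(u)$ is a trigonometric polynomial of bounded degree, and $\beta\ne0$. So each entry of $p(x)$ is a sum, over a bounded set of $\mathbf m\in\mathbb Z^D$, of a $1$-bounded function of $\psi(x,u)$ times
\begin{equation}\label{eq:term}
\big(\E_{z_1}e(\mathbf m\cdot z_1(u))\big)^{\sum_j\beta_j}\,e(\mathbf m\cdot\theta(x,u)).
\end{equation}
The first factor in \eqref{eq:term} has type $T'$ in $x$. By \eqref{eq:bohr}, it vanishes unless there are integers $|n_\lambda|\le P$ for which the form
\[\Lambda(z)=\mathbf m\cdot z(u)-\sum_{\lambda\text{ active}}n_\lambda\lambda(z)\]
vanishes on $Z$. When they exist, choose such integers as a function of $\mathbf m$ and the active family.

A form that vanishes on $Z$ is an integer combination of coordinates of differences $z(u')-z(u'')$ with $Y_{T'}(u')=Y_{T'}(u'')$. For such a pair, $\theta(x,u')-\theta(x,u'')$ has type $T'$ in $x$, by linearity. Hence $\Lambda(\theta(x,\cdot))$ has type $T'$. It follows that \eqref{eq:term} is a $1$-bounded function of type $T'$ times
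\[\prod_{\lambda\text{ active}}e\big(\lambda(\theta(x,\cdot))\big)^{n_\lambda}.\]
Each phase in this product is some $g_{i,\chi}(x,x_{\le i})$, evaluated inside $E_{i,\chi}$. Replace it by its low approximation from Lemma~\ref{lem:dich}, and round the functions of type $T'$.

For a sufficiently small non-negligible $\gamma$, this approximates $p$ by an $M'$-low function, with $M'$ bounded and expected $L^1$ error at most $\eps/8$. Moving each value to a nearest probability vector at most doubles the error. So, on average over $u$ and the construction, the cube $\{(x,u)\}_x$ carries an $M'$-low function of value at least $3\eps/4$.

Finally, for fixed $u$, each step in the construction of this cube is within $o(1)$ of a random restriction, conditionally on the earlier steps. Let $d$ be a lower bound for its dimension, which we may take to be large. Monotonicity gives $\Val_\Sigma(M',d)\ge3\eps/4-o(1)$.
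\end{proof}

\section{The Replacement Theorem}\label{sec:repl}

\begin{theorem}[Replacement]\label{thm:repl}
Let $|S|\ge2$. There is $\kappa(\delta)$, non-negligible in terms of $\delta$ alone, with the following property. Suppose that, in a constraint system of size $M$ on $[k]^n$, some function of type $S$ has value at least $\delta$. Then $\Val_{[k]}(M',n^{1/M'})\ge\kappa(\delta)$, where $M'$ is bounded in terms of $M$ and $\delta$.
\end{theorem}
\begin{proof}
We use the following energy increment twice. Let $p$ take values in the probability vectors. Maintain a random restriction, a partition of it, and the conditional expectation $\bar p$ of $p$ with respect to this partition. Suppose that, after a further restriction and a refinement of the partition, an entry of $p-\bar p$ has average correlation at least $\eta$ with a $1$-bounded measurable function. Then updating $\bar p$ increases $\E\|\bar p\|_2^2$ by at least $\eta^2$. This can happen at most $\eta^{-2}$ times. In both uses, $\eta$ is independent of the current partition.

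\textbf{The finest lift.} Let $T=S\times J$, and let $p=\be_a$ for the given function $a$. We use partitions generated by basic functions. If $\E\val(\bar p)<\delta/2$, then $\E\langle p-\bar p,G\rangle>\delta/2$. Split this expression according to $\alpha$ and the values of $\phi$ and $b$. We find a function $f=(p-\bar p)_\alpha\one[\phi=\phi_0]$ which has non-negligible average correlation with a product $\prod_{s,i}\one[b_{is}=\beta_{is}]$.

The factor indexed by $\sigma=(s,i)$ is $\sigma i$-insensitive. By Lemma~\ref{lem:box}(1) and (2), $f$ has non-negligible average $\square$-norm after we restrict to the fifth root of the dimension. Adjoining $\phi$ and $|T|$ further basic functions gives an increment. When the process stops, we have $\Val_\Sigma(M_0,d_0)\ge\delta/2$ with $M_0$ bounded and $d_0$ large.

\textbf{Merging two letters.} Let $\Sigma^+$, $\Sigma$ and $\tau$ be as in Lemma~\ref{lem:merge}, and suppose that $\Val_{\Sigma^+}(M_0,d_0)\ge\delta_0$. With probability at least $\delta_0/2$, the restricted system has an $M_0$-low function $a$ over $\Sigma^+$ of value at least $\delta_0/2$. Fix such a system and such an $a$. Let $p$ be the average of $\be_a$ over the random splitting of $\tau$. Then $p$ has type $T$ over $\Sigma$, and $\val(p)=\val(a)$.

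Run the increment for as long as $\E\|p-\bar p\|_1>\delta_0/8$. While this holds,
\[\E\langle p-\bar p,\be_a\rangle=\E\|p-\bar p\|_2^2\ge(\delta_0/8)^2/M,\]
where on the left the restriction is lifted to $\Sigma^+$ at random. Split the left side according to the values of the basic functions that determine $a$. We find an $\alpha$, and a product $h$ of at most $M_0$ functions that are $Q$-simple, such that $(p-\bar p)_\alpha h$ has non-negligible average $\square$-norm over $\Sigma^+$.

This function has type $T$ over $\Sigma$, so Lemma~\ref{lem:merge} applies to it. We get an increment by restricting, and adjoining boundedly many basic functions and the value of one $\tau$-linear map rounded to a mesh $1/M_1$. Here $M_1$ is bounded. Before rounding, add an independent uniform constant to this map, which does not affect the correlation.

At the end, $\bar p$ is a function of a bounded tuple $\psi$ of basic functions and of the grid cell of a $\tau$-linear map $\theta$ into $\T^D$, with $D$ bounded. Include $\phi$ in $\psi$. Because of the random constants, each coordinate of $\theta$ at a random point is uniformly distributed. Take a large bounded multiple $M_2$ of $M_1$. Adding a uniform $t\in[0,1/M_2)^D$ changes the cell with probability at most $DM_1/M_2\le\delta_0/8$.

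The expected value after this shift is at least $\delta_0/4$. So with probability at least $\delta_0/8$, the hypothesis of Proposition~\ref{prop:elim} holds with $M_2$ and $\delta_0/8$. Consequently
\[\Val_\Sigma(M_3,d_3)\ge\delta_0^2\,\eps(\delta_0/8)/32\]
for some bounded $M_3$ and large $d_3$. The right side depends only on $\delta_0$. Fewer than $k^2$ merges lead from the finest lift to $[k]$, and the theorem follows.
\end{proof}

\section{From Points to Lines}\label{sec:final}

\subsection{General setup}
Let $\cK$ be a nonempty down-closed family of proper subsets of $[k]$. A \emph{$\cK$-coloring with $K$ colors} is a tuple $\xi=(\xi_S)_{S\in\cK}$, where $\xi_S:[k]^n\to[K]$ has type $S$. A set $R\subseteq[K]^{\cK}$ is \emph{admissible} if $R=\bigcap_{i\in[k]}R_i$, where membership of $R_i$ depends only on the entries $S$ with $i\notin S$.

A function of type $S\ne[k]$ extends to words over $[k]\cup\{*\}$, by reading $*$ as any letter outside $S$. For a random $\cK$-coloring $\xi$, the \emph{point law} is the law of $\xi(x)$ for uniform $x$. The \emph{line law} is the law of $\xi(\ell)$, where each $\ell_c$ is independently $*$ with probability $n^{-2/3}$, and is otherwise uniform in $[k]$.

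A \emph{refinement to dimension $m$} restricts $\xi$ to a random $m$-dimensional subspace, whose law may depend on $\xi$. We require that, for each $\xi$, a random point of the random subspace be within $1/m-1/n$ of uniform. Random restrictions are refinements, and a composition of refinements is a refinement.

\begin{lemma}\label{lem:tile}
Let $\theta\in\T^n$, $s\in[k]$ and $m=n^{1/20}$. There is a random $m$-dimensional subspace on which $\sum_{c\in Y_s(x)}\theta_c$ varies by at most $2/m$, and whose random point is within $1/(2m)$ of uniform.
\end{lemma}
\begin{proof}
There is a set $I$ of at least $m^{16}$ coordinates on which $\theta_c$ is within $m^{-4}$ of a common value $\theta^*$. By Dirichlet's theorem, $\|q\theta^*\|_\T\le m^{-2}$ for some $1\le q\le m^2$. Take $m$ random disjoint $q$-subsets of $I$ as wildcard sets, and put uniform letters elsewhere. The sum of $\theta_c$ over each wildcard set is within $2m^{-2}$ of zero, which gives the first claim.

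Overwriting one random coordinate of $I$ by a given letter moves the uniform law by at most $\sqrt{k/|I|}$, by a variance computation. We overwrite at most $m^3$ coordinates, and independent choices of them collide with probability at most $m^{-10}$. So the total distance is at most $\sqrt k\,m^{-5}+m^{-10}$.
\end{proof}

\subsection{Removing one coloring}

\begin{proposition}\label{prop:main}
There are functions $\kappa_\cK(\delta)$ and $F_\cK(K,\delta)$, with
\[1/\kappa_\cK(\delta)\le\exp_{|\cK|k^{O(1)}H}(1/\delta),\qquad F_\cK(K,\delta)\le\exp_{|\cK|k^{O(1)}H}(K+1/\delta),\]
for which the following holds. Let $n\ge F=F_\cK(K,\delta)$, and consider a random $\cK$-coloring of $[k]^n$ with $K$ colors and point law $\nu$. Then it has a refinement to dimension at least $n^{1/F}$ whose line law $\lambda$ satisfies
\[\lambda(R)\ge\kappa_\cK(\delta)\quad\text{for every admissible $R$ with $\nu(R)\ge\delta$.}\]
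\end{proposition}
\begin{proof}
If $\cK=\{\emptyset\}$, then $\lambda=\nu$. Otherwise choose $S\in\cK$ of maximum size. Put $\cK'=\cK\setminus\{S\}$ and $J=[k]\setminus S$. Every $S'\in\cK'$ omits some element of $S$. Call $R$ \emph{relevant} if it is admissible and $\nu(R)\ge\delta$. If $|S|\ge2$, put
\[\kappa_3=\tfrac{\delta}{16}\,\kappa(\tfrac\delta{16}),\qquad\kappa_2=\tfrac{\delta}{16}\,\kappa_3,\qquad\kappa_1=\tfrac\delta4\,\kappa_2,\]
with $\kappa$ from Theorem~\ref{thm:repl}. If $|S|=1$, put $\kappa_1=\delta/4$. In both cases let
\[\kappa_0=\kappa_\cK(\delta)=\kappa_1\kappa_{\cK'}(\kappa_1/4)/12.\]

We maintain a refinement of the given coloring, still called $\xi$, and a tuple $\phi$ of $Q$-simple functions on it. Initially $\phi$ is empty and $Q=2$. On each outcome, let $q=\E[\be_\xi\mid\phi]$ be the conditional law of the entire color tuple, and let $p$ be its marginal on $\xi_S$. Let $\nu^*$ be the current point law with $\xi_S(x)$ replaced by a fresh sample from $p(x)$. The current point law itself gives mass at least $\delta/2$ to every relevant set.

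An \emph{improvement} consists of a further refinement and an enlargement of $\phi$ such that $\E\|q_{\rm new}-q\|_1\ge\eta$. Here $\eta$ will be non-negligible in terms of $K$, $\delta$ and $\kappa_0$ only. An improvement decreases $\E\|\be_\xi-q\|_2^2$ by at least $\eta^2K^{-2^k}-o(1)$. We show that in every round we either finish or find an improvement.

\textbf{Case 1: $|S|\ge2$ and $\nu^*(R)<\kappa_1$ for some relevant $R$.} Let $G'_\alpha(x)$ indicate that $\xi(x)$ lies in $\bigcap_{i\in J}R_i$ once its entry $S$ is changed to $\alpha$. Call $x$ \emph{bad} if $\langle p(x),G'(x)\rangle<\kappa_2$. The sets $R_s$ with $s\in S$ do not involve the entry $S$. Therefore
\[\nu^*(R)\ge\kappa_2\Pr[\xi(x)\in R,\ x\text{ not bad}],\]
and so $\Pr[\xi(x)\in R,\ x\text{ bad}]\ge\delta/4$.

Put $\bar G=\E[G'\one_{\rm bad}\mid\phi]$. Then $\E\bar G_{\xi_S}=\E\langle p,G'\rangle\one_{\rm bad}\le\kappa_2$, so $\Pr[\bar G_{\xi_S}>\kappa_3/2]\le\delta/8$. Define
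\[G_\alpha=G'_\alpha\,\one_{\rm bad}\,\one[\bar G_\alpha\le\kappa_3/2].\]
On each outcome, $G$ comes from a constraint system with $b_{is}=(\xi_{S'}:S'\in\cK,\ i,s\notin S')$. The predicate $\mathsf P_*$ is badness. The predicate $\mathsf P_i$ is membership of $R_i$ together with the condition on $\bar G_\alpha$.

The expected value of $\xi_S$ is at least $\delta/8$, so its value is at least $\delta/16$ with probability at least $\delta/16$. By Theorem~\ref{thm:repl}, after a random restriction we can choose an $M'$-low function $a$ with $\E G_a\ge\kappa_3$. Adjoin to $\phi$ the indicators of the level sets of $a$. They are $Q^{M'}$-simple.

View $G_\alpha$ as a function of $\phi$ and the color tuple. For every $\alpha$, its average over a tuple drawn from $q$ is at most $\kappa_3/2$. With $\alpha=a$ and a tuple drawn from $q_{\rm new}$, its expected average is at least $\kappa_3$. Thus $\E\|q_{\rm new}-q\|_1\ge\kappa_3/2$.

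\textbf{Case 2: $S=\{s\}$ and $\nu^*(R)<\kappa_1$ for some relevant $R$.} Here simple functions are constant. The current point law and $\nu^*$ differ by at least $\delta/4$ on $R$. So there is a color tuple $(\alpha_{S'})$ such that $f=\one[\xi_S=\alpha_S]-p_{\alpha_S}$ has average correlation at least $\delta K^{-2^k}/4$ with $\prod_{S'\in\cK'}\one[\xi_{S'}=\alpha_{S'}]$.

Choose distinct $i,j\in J$. Every $S'$ has size at most one. Hence this product is a function of $Y_i$ times a function of the word in which $s$ and $i$ are merged into one letter $\circ$. We thus have a $3$-wise correlation in which the letters $s,i,j$ give the triples $(1,0,\circ)$, $(0,1,\circ)$ and $(0,0,j)$.

By Lemma~\ref{lem:phase}, after restricting to the fifth root of the dimension, $f$ has non-negligible average correlation with a phase $e(\sum_{c\in Y_s}\theta_c)$. Refine further using Lemma~\ref{lem:tile}. The phase becomes nearly constant, so the mean of $f$ on the subspace has non-negligible expected absolute value. This is an improvement.

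\textbf{Case 3: $\nu^*(R)\ge\kappa_1$ for all relevant $R$.} Let $(\zeta_s)_{s\in S}$ be colorings of types $S\setminus\{s\}$ which together determine $\phi$. Round $p$ to within $\kappa_0$ in $\ell^1$, using a fixed finite set of probability vectors. Form a $\cK'$-coloring $\xi'$ as follows. Drop $\xi_S$, append $\zeta_s$ to $\xi_{S\setminus\{s\}}$, and append to $\xi_\emptyset$ the table that expresses the rounded $p$ in terms of $(\zeta_s)$. The rounded $p$ is now a fixed function $\tilde p$ of the tuple $\xi'_{<S}=(\xi'_{S'})_{S'\subsetneq S}$.

Apply the proposition to $\xi'$, with density $\kappa_1/4$. Let $\nu'$ be the point law of $\xi'$ before the resulting refinement, and $\lambda'$ its line law afterwards. Carry $\xi$, $\phi$ and $p$ along.

Independently of all this, choose a random map $\varrho$ by sampling $\varrho(y)$ from $\tilde p(y)$ for each possible value $y$ of $\xi'_{<S}$. Let $R_\varrho$ be the set of values of $\xi'$ that give an element of $R$ when the entry $S$ is set to $\varrho(\xi'_{<S})$. This set is admissible, because subsets of $S$ avoid $J$.

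For relevant $R$ we have $\E_\varrho\nu'(R_\varrho)\ge\kappa_1-\kappa_0\ge\kappa_1/2$. So $\nu'(R_\varrho)\ge\kappa_1/4$ with probability at least $\kappa_1/4$. The same refinement serves every $\varrho$, and hence $\E_\varrho\lambda'(R_\varrho)\ge3\kappa_0$. Let $\lambda$ be the new line law of $\xi$, and let $\lambda^*$ be this law with $\xi_S(\ell)$ replaced by a sample from $p(\ell)$. We have shown that $\lambda^*(R)\ge2\kappa_0$.

If $\lambda(R)\ge\kappa_0$ for all relevant $R$, we are done. Otherwise there is a color tuple for which $f=\one[\xi_S=\alpha_S]-p_{\alpha_S}$ satisfies
\[\E\Big|\E_\ell f(\ell)\prod_{S'\in\cK'}\one[\xi_{S'}(\ell)=\alpha_{S'}]\Big|\ge\kappa_0K^{-2^k}.\]
Let $x_c=\ell_c$ if $\ell_c\in S$, and let $y_c=\ell_c$ if $\ell_c\in J$. In all other cases let these variables equal $\bullet$. Given $y$, each factor of the product has type $S\setminus\{s\}$ in $x$ for some $s\in S$. So Lemma~\ref{lem:product} applies, with the coarsest lift and $y^\circ=\bullet$.

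After a restriction, $f$ therefore has average correlation at least $4^{-k}\kappa_0K^{-2^k}/2$ with a product of $|S|$ Boolean functions of types $S\setminus\{s\}$. Adjoining these functions to $\phi$ is an improvement.

\textbf{Bounds.} In this paragraph, bounded means bounded in terms of $K$, $\delta$ and $\kappa_0$. The gain $\eta$ depends neither on $Q$ nor on the length of $\phi$, so the number $t$ of rounds is bounded. Each round adds at most $K+k$ functions to $\phi$. Hence all the systems in Case~1 have bounded size, and one bounded $M'$ serves for all of them. Here we use that Theorem~\ref{thm:repl} is uniform in $Q$. It follows that $Q\le2^{M'^t}$ throughout. So $\xi'$ always has at most $K'$ colors, for a bounded $K'$.

In each round we take a root of the dimension, of order bounded in terms of these quantities and $F_{\cK'}(K',\kappa_1/4)$. Thus $F_\cK$ is obtained from $F_{\cK'}$ and $1/\kappa_0$ by composing with $k^{O(1)}H$ further exponentials. We also take $F_\cK$ large enough that every dimension encountered meets the requirements above.

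To see that heights only add, note that we may pass to the recursion
\[(K,\delta)\longmapsto(K',\kappa_1/4)\]
in two stages. The successive densities do not depend on $K$, and each costs $k^{O(1)}H$ exponentials. They determine all the values of $\kappa_0$, whose reciprocals are therefore at most $X=\exp_{|\cK|k^{O(1)}H}(1/\delta)$. Starting from $K+X$, the successive numbers of colors cost $k^{O(1)}H$ exponentials each. So do the successive values of $F$ on the way back. This gives the stated bounds.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=2$ is Sperner's theorem. Let $k\ge3$, and let $A\subseteq[k]^n$ have density at least $\delta$. Take $\cK$ to be the family of all proper subsets of $[k]$. Every function on $[k]^n$ has type $[k]\setminus\{i\}$, so we may put $\xi_{[k]\setminus\{i\}}=\one_A$ for each $i$. Let the other colorings be constant. Then $\xi_{[k]\setminus\{i\}}(\ell)=\one_A(\ell(i))$.

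Let $R$ require all $k$ of these entries to equal $1$. This set is admissible, and $\nu(R)\ge\delta$. Proposition~\ref{prop:main} gives a random subspace of dimension $m\ge n^{1/F}$ in which $\ell(1),\dots,\ell(k)$ all lie in $A$ with probability at least $\kappa_\cK(\delta)$. The probability that $\ell$ has no wildcard is at most $e^{-m^{1/3}}$. Hence $A$ contains a line as soon as $n\ge\exp_{2^kk^{O(1)}H}(1/\delta)$.

We have shown that the heights $H_k$ in the bound $\DHJ(k,\delta)\le\exp_{H_k}(1/\delta)$ may be taken to be increasing, with $H_2=O(1)$ and $H_k\le2^kk^{O(1)}H_{k-1}$. Therefore $H_k\le2^{O(k^2)}$.
\end{proof}

\end{document}
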